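\documentclass{amsart}
\usepackage{amsmath, amssymb, enumitem}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\operatorname}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\title{On quantum saturation for $\operatorname{Sp}(2n)$}
\author{Claude}
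\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the saturation problem for the fusion rules of the symplectic groups. Let $\V(\vec\lambda,\ell)$ be the space of conformal blocks for $\Sp(2n)$ on the projective line, with weights $\vec\lambda=(\lambda_1,\dots,\lambda_s)$ and level $\ell$. We prove that $\V(N\vec\lambda,N\ell)\ne0$ for some $N>0$ if and only if
$$
\V(2\vec\lambda,2\ell)\ne 0 .
$$
The rank, the level and the number of points are arbitrary, and the factor $2$ is optimal for $n\ge2$. This is the type $C$ counterpart of Belkale's quantum saturation theorem for $\SL(n)$, and it extends the Belkale--Kumar saturation theorem from tensor products to fusion products.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns saturation for the fusion product of representations of $\Sp(2n)$. We show that a space of conformal blocks which becomes nonzero when its weights and level are multiplied by some integer is already nonzero when they are doubled. As a consequence, a single Verlinde number decides whether given conjugacy classes of finite order in the compact symplectic group contain matrices with product $1$.

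Our argument resembles in one respect the strategy of Kapovich--Kumar--Millson \cite{KKM} and Kiers \cite{Kiers} for tensor products of spin groups. They use the multiplication of invariants to reduce saturation on a whole cone to a check on finitely many of its elements, and Kiers reaches these elements through explicit extremal rays. Their check runs over a Hilbert basis, which is out of reach in general rank. We show that for symplectic fusion rules it suffices to examine $2n$ explicit extremal rays. They are far from generating the cone, but the product of the corresponding conformal blocks splits the Frobenius morphism. This lets us divide certain elements of the cone by a large prime.

\subsection{The Quantum Saturation Problem}

Let $G$ be a simple, simply-connected complex group with highest root $\theta$. A dominant weight $\lambda$ has \emph{level at most} $\ell$ if $\lambda(\theta^\vee)\le\ell$. To $s$ such weights and $s$ distinct points of $\mathbb P^1$ one attaches the space of conformal blocks $\V(\vec\lambda,\ell)$. Its dimension does not depend on the points or on the order of the weights, and does not change when a zero weight is added. For $s=3$ these dimensions are the structure constants of the fusion ring. For fixed $\vec\lambda$ and large $\ell$ one recovers $\dim(V(\lambda_1)\otimes\dots\otimes V(\lambda_s))^G$.

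\begin{definition}
Let $\mathcal R_s(G)$ be the set of $(\vec\lambda,\ell)$ with $\V(\vec\lambda,\ell)\ne0$. Let $\mathcal C_s(G)$ be the set of $(\vec\lambda,\ell)$ such that $\sum\lambda_j$ is in the root lattice and $(N\vec\lambda,N\ell)\in\mathcal R_s(G)$ for some $N>0$. A positive integer $k$ is a quantum saturation factor for $G$ if $k\,\mathcal C_s(G)\subseteq\mathcal R_s(G)$ for all $s$.
\end{definition}

\begin{problem}\label{prob}
Find the least quantum saturation factor for $G$.
\end{problem}

For $\SL(n)$ the answer is $1$, by Belkale's extension \cite{Bel} of the Knutson--Tao theorem \cite{KT}; see \cite{Fei} for recent work on three-point blocks in this type. For the other classical groups, the known saturation theorems concern tensor products, that is, large $\ell$. There the factor $2$ was obtained for $\Sp(2n)$ and $\op{SO}(2n+1)$ by Belkale and Kumar \cite{BK10}, for $\op{SO}(2n)$ by Sam \cite{Sam}, and for $\op{Spin}(2n+1)$ by Hong and Shen \cite{HS}. The factor $1$ for $\op{Spin}(2n)$ is proved in \cite{KKM,Kiers} for $n=4,5,6$, and in the recent preprint \cite{OAI} for all $n$. To our knowledge, no quantum saturation factor independent of the rank was known in type $B$, $C$ or $D$. We settle Problem \ref{prob} in type $C$.

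Write a dominant weight of $\Sp(2n)$ as a partition $(\lambda^{(1)}\ge\dots\ge\lambda^{(n)})$, so that $\lambda(\theta^\vee)=\lambda^{(1)}$.

\begin{theorem}\label{main}
Let $G=\Sp(2n)$, let $\ell\ge1$, and let $\lambda_1,\dots,\lambda_s$ be dominant weights of level at most $\ell$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\V(N\vec\lambda,N\ell)\ne0$ for some $N>0$;
\item there are $A_1,\dots,A_s\in\Sp(2n)\cap\op U(2n)$ with $A_1\cdots A_s=1$ such that $A_j$ has eigenvalues $\exp(\pm\pi\sqrt{-1}\,\lambda_j^{(k)}/\ell)$, $1\le k\le n$;
\item $\V(2\vec\lambda,2\ell)\ne0$.
\end{enumerate}
For $n\ge2$, the least quantum saturation factor for $\Sp(2n)$ is $2$.
\end{theorem}

The equivalence of (a) and (b) is known; what is new is that they imply (c). The proof is completed in Section \ref{proof} and has two halves. In Section \ref{reduction} we show, by passing to characteristic $p$, that a space of conformal blocks is nonzero as soon as two consecutive multiples of it contain elements with proportional leading exponents. In Section \ref{dets} we construct the splitting needed for this, and we produce the two elements as determinants. The argument of \cite{BK10}, by restriction from $\SL(2n)$, is not available at finite level: the comparison on which it rests is false there (Section \ref{typeA}).

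Several of our tools are borrowed. Frobenius splitting is due to Mehta and Ramanathan \cite{MR85}, and was applied to moduli of parabolic vector bundles by Mehta and Ramadas \cite{MR96}. The use of leading terms, and Lemma \ref{knutson} in particular, come from Knutson \cite{Knu}. Lemma \ref{degree} is modelled on Mathieu's canonical splittings \cite{Mat}. Products of minors on cyclic intervals appear in the splitting of Grassmannians along positroid varieties \cite{KLS}. Our determinants are theta functions in the sense of Faltings \cite{Fal}, written as quiver semi-invariants in the manner of \cite{DW}.

Section \ref{related} extends the result to curves of positive genus and comments on the remaining types, which we do not treat.

\section{Notation and Preliminaries}

The following conventions hold throughout.

\begin{enumerate}[label=$\bullet$]
\item $G=\Sp(2n)$, defined over $\Z$, preserves the alternating form with $\langle e_k,e_{2n+1-k}\rangle=1$ for $k\le n$ and all other pairs of basis vectors orthogonal;
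\item $H$, $U$ and $B^-$ are its diagonal, upper unitriangular and lower triangular subgroups;
\item $\omega_1,\dots,\omega_n$ are the fundamental weights, $\rho$ is their sum, and $\omega_0=0$;
\item for $k\in\Z$, $\bar k$ is the element of $\{0,\dots,n\}$ with $k\equiv\pm\bar k \pmod{2n}$, so that the product of the first $c$ diagonal entries of $h\in H$ is $\omega_{\bar c}(h)$ for $0\le c\le 2n$;
\item a weight of level at most $\ell$ is uniquely a sum $\omega_{c_1}+\dots+\omega_{c_\ell}$ with $0\le c_1\le\dots\le c_\ell\le n$, and $c_1,\dots,c_\ell$ are its \emph{heights} at level $\ell$;
\item $\alpha_1,\dots,\alpha_n$ are the simple roots, $\alpha_0=-\theta$, and $x_i(t)=1+tE_i$ is the root subgroup of $\alpha_i$;
\item the weights are renamed $\vec\lambda=(\lambda_0,\lambda_1,\dots,\lambda_m,\lambda_\infty)$, and after adding zero weights we assume that $m$ is even and positive.
\end{enumerate}

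Index the columns of a matrix in $G$ modulo $2n$. For $0\le i\le n$, right multiplication by $x_i(t)$ adds $\pm t$ times column $k$ to column $k+1$, for each $k$ with $\bar k=i$. No column is both a source and a target of these operations.

\subsection{Conformal blocks as functions}

Let $K$ be an algebraically closed field and $\zeta=(\zeta_1,\dots,\zeta_m)\in(K^\times)^m$. Let $d_i$ be the number of heights of $\lambda_0$, at level $\ell$, that equal $i$.

\begin{definition}
A regular function $f$ on $G_K^m$ has type $(\vec\lambda,\ell)$ if
\begin{enumerate}[label=(V\arabic*)]
\item $f(b_1g_1,\dots,b_mg_m)=\lambda_1(b_1)\cdots\lambda_m(b_m)\,f(g_1,\dots,g_m)$ for $b_j\in B^-$;
\item $f(g_1h,\dots,g_mh)=(\lambda_\infty-\lambda_0)(h)\,f(g_1,\dots,g_m)$ for $h\in H$;
\item for $0\le i\le n$, the degree in $t$ of $f\big(g_1x_i(t/\zeta_1),\dots,g_mx_i(t/\zeta_m)\big)$ is at most $d_i$.
\end{enumerate}
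We write $\deg_i f$ for the degree in \textup{(V3)}.
\end{definition}

\begin{proposition}\label{model}
If $K=\C$ and the numbers $z_j=\zeta_j^{2n}$ are distinct, then the functions of type $(\vec\lambda,\ell)$ form a space of dimension $\dim\V(\vec\lambda,\ell)$.
\end{proposition}

\begin{proof}
Put $Q=V(\lambda_1)\otimes\dots\otimes V(\lambda_m)$, $d=\ell-\lambda_\infty(\theta^\vee)$ and $T=\sum_{j=1}^m z_jE_\theta^{(j)}$, where the superscript indicates the tensor factor. By \cite{FSV}, $\dim\V(\vec\lambda,\ell)$ is the dimension of the space of highest weight vectors of weight $\lambda_\infty$ in $V(\lambda_0)\otimes Q$ that are killed by $T^{d+1}$.

A highest weight vector in $V(\lambda_0)\otimes Q$ is determined by its coefficient $v\in Q$ along the highest weight vector of $V(\lambda_0)$. For weight $\lambda_\infty$, the coefficients that occur are the vectors of weight $\lambda_\infty-\lambda_0$ killed by $(\sum_jE_i^{(j)})^{d_i+1}$ for $1\le i\le n$ \cite{PRV}. Since $T$ commutes with $U$, the remaining condition is $T^{d+1}v=0$. The operators $T$ and $T'=\sum_jz_j^{-1}E_0^{(j)}$ give an action of $\mathfrak{sl}_2$ for which $v$ has weight $d_0-d$. So this condition is equivalent to $(T')^{d_0+1}v=0$.

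Choose $h_j\in H$ with $\alpha_i(h_j)=\zeta_j^{-1}$ for $1\le i\le n$. Then $\alpha_0(h_j)=\zeta_j^{2n-1}$, so conjugation by $(h_1,\dots,h_m)$ turns our $n+1$ operators into $\sum_j\zeta_j^{-1}E_i^{(j)}$, $0\le i\le n$. By the Borel--Weil theorem, the functions satisfying (V1) form the module $Q$ under right translation. The conditions on $v$ become (V2) and (V3).
\end{proof}

Types add when functions are multiplied. In particular $\mathcal R_s(G)$ is closed under addition.

Now let the $\zeta_j$ be indeterminates, and put $\mathcal A=\Z[\zeta_1^{\pm1},\dots,\zeta_m^{\pm1}]\otimes\Z[G^m]$. An element of $\mathcal A$ has type $(\vec\lambda,\ell)$ if it does over $\overline{\Q(\zeta)}$. Conditions (V1)--(V3) are then polynomial identities with integer coefficients, so they persist in every characteristic.

\subsection{Semistability}

Put $z_0=0$ and $z_\infty=\infty$, and fix distinct $z_1,\dots,z_m\in\C^\times$. At each of these $m+2$ points $z_j$ choose a complete isotropic flag $F^j_\bullet$ in $\C^{2n}$, so that $F^j_{2n-c}=(F^j_c)^\perp$. For a subbundle $\cS$ of rank $r$ of the trivial bundle $\mathcal O^{2n}$ on $\mathbb P^1$, set
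$$
s^j_c=\dim(\cS_{z_j}\cap F^j_c),\qquad
\wt_j\cS=\sum_{c}\,(s^j_c+s^j_{2n-c}-r),\qquad
\pdeg\cS=2\ell\deg\cS+\sum_j\wt_j\cS ,
$$
where $c$ runs over the heights of $\lambda_j$. This is $2\ell$ times the usual parabolic degree for the weights $\pm\lambda_j^{(k)}/2\ell$. The following is the symplectic case of the standard relation between conformal blocks, unitary local systems and parabolic bundles; see \cite{TW} and \cite{BK16}.

\begin{theorem}\label{TW}
Suppose $\lambda_j(\theta^\vee)<\ell$ for all $j$. Then conditions (a) and (b) of Theorem \ref{main} are equivalent. They hold if and only if, for general flags, every isotropic subbundle $\cS$ has $\pdeg\cS\le0$.
\end{theorem}

\begin{corollary}\label{ss}
For arbitrary weights of level at most $\ell$, (a) implies (b). Moreover (b) implies that, for very general flags, every subbundle $\cS$ has $\pdeg\cS\le0$.
\end{corollary}

\begin{proof}
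Theorem \ref{TW} applies to $(q\vec\lambda,q\ell+1)$ for each integer $q\ge1$. If $(\vec\lambda,\ell)$ satisfies (a), then so do these tuples, because $(\vec 0,1)\in\mathcal R_s(G)$. Letting $q\to\infty$ gives (b), by compactness.

Now assume (b). The tuples of conjugacy classes admitting a product equal to $1$ form a convex set in the product of the fundamental alcoves \cite{MW}, and this set contains $0$. So each $(q\vec\lambda,q\ell+1)$ satisfies (b). For very general flags the inequalities of Theorem \ref{TW} hold for all $q$ at once. Dividing by $q$ and passing to the limit gives $\pdeg\cS\le0$ for isotropic $\cS$.

For any $\cS$, the definition gives $\pdeg\cS^\perp=\pdeg\cS$. The subbundle $\mathcal I=\cS\cap\cS^\perp$ is isotropic, and $\mathcal I^\perp$ is the saturation of $\cS+\cS^\perp$. Parabolic degree is supermodular, so $2\pdeg\cS\le\pdeg\mathcal I+\pdeg\mathcal I^\perp=2\pdeg\mathcal I\le0$.
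\end{proof}

\subsection{Tuples of matrices}

The group $\SL(R)\times\SL(R)$ acts on tuples of complex $R\times R$ matrices by left and right multiplication. The \emph{null cone} is the common zero set of the homogeneous invariants of positive degree.

\begin{theorem}[\cite{King}, \cite{DM}]\label{null}
Let $N\ge R$. For a tuple $(P_\iota)$ of $R\times R$ matrices, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $(P_\iota)$ is not in the null cone;
\item $\dim\sum_\iota P_\iota Y\ge\dim Y$ for every subspace $Y\subseteq\C^R$;
\item $\det(\sum_\iota X_\iota\otimes P_\iota)\ne0$ for some $N\times N$ matrices $X_\iota$.
\end{enumerate}
\end{theorem}

The equivalence of (i) and (ii) is King's criterion, and (iii) is due to Derksen and Makam. By Zariski density, the $X_\iota$ may be taken to have integer entries.

\section{Reduction to two elements}\label{reduction}

\subsection{Leading exponents}

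List the numbers $0,\dots,n$ in the zigzag order
\begin{align}\label{zigzag}
0,\ n,\ 1,\ n-1,\ 2,\ n-2,\ \dots
\end{align}
Consecutive terms differ by $n,n-1,\dots,1$. For $1\le c\le n$, let $a<b$ be the two consecutive terms that differ by $c$, and put $J_c=\{a+1,\dots,b\}$. Then $J_1\subset\dots\subset J_n=\{1,\dots,n\}$. Let $w\in G(\Z)$ be the permutation matrix taking $\{1,\dots,c\}$ to $J_c$ for every $c$.

Fix a reduced word $(i_1,\dots,i_D)$ for the longest element of the Weyl group. Let $r_i(y)$ be the image of $\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ under the homomorphism $\SL(2)\to G$ attached to $\alpha_i$, and put
$$
w_0=r_{i_1}(0)\cdots r_{i_D}(0),\qquad u(y)=r_{i_1}(y_1)\cdots r_{i_D}(y_D)\,w_0^{-1}.
$$
Then $u(y)$ is a product of one element from each positive root subgroup, with parameters $\pm y_k$. Hence $u$ is an isomorphism $\mathbb A^D\to U$ over $\Z$. Let $\Delta_c$ denote the top left $c\times c$ minor.

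\begin{lemma}\label{knutson}
In the lexicographic order with $y_1>\dots>y_D$, the leading term of $\prod_{c=1}^n\Delta_c(u(y)w_0)$ is $y_1\cdots y_D$.
\end{lemma}

\begin{proof}
We have $\Delta_c(r_i(y)g)=\Delta_c(g)$ for $i\ne c$, while $\Delta_c(r_c(y)g)$ is $y\,\Delta_c(g)$ plus a term free of $y$. Removing the factors $r_{i_k}(y_k)$ from the left one at a time, we see that $\Delta_c(u(y)w_0)$ has leading term $\prod_{i_k=c}y_k$.
\end{proof}

Substituting $g_j=u(y^j)w^{-1}$, with $m$ separate sets of variables $y^j$, gives a homomorphism $\mathcal A\to\Z[\zeta^{\pm1},y]$. It is injective on the elements of any one type, since $B^-Uw^{-1}$ is dense in $G$. Order monomials lexicographically, with
$$
\zeta_m>\dots>\zeta_1>y^1_1>\dots>y^1_D>y^2_1>\dots>y^m_D .
$$
For a nonzero $f\in\mathcal A$ of some type, let $\lead f\in\Z^m\times\Z^{mD}$ be the exponent of its leading monomial, and let $\lead_yf\in\Z^{mD}$ be the second component. Put $\one=(1,\dots,1)\in\Z^{mD}$. The next statement will be proved in Section \ref{splitting}.

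\begin{proposition}\label{sigma}
There is a nonzero $\sigma\in\mathcal A$ which satisfies \textup{(V1)} with all weights equal to $2\rho$, satisfies \textup{(V2)} with weight $0$, has $\deg_i\sigma\le2$ for $0\le i\le n$, and has $\lead_y\sigma=\one$.
\end{proposition}

\subsection{The trace of Frobenius}

Let $K$ be algebraically closed of characteristic $p$. For dominant weights $\mu=(\mu_1,\dots,\mu_m)$, let $H^0(\mu)$ be the space of functions on $G_K^m$ satisfying (V1) with these weights. It is the space of sections of a line bundle on $(B^-\backslash G)^m$, and the anticanonical bundle corresponds to $(2\rho,\dots,2\rho)$, which we abbreviate to $2\rho$. Twisting the Cartier operator $F_*\Omega^{mD}\to\Omega^{mD}$ by the bundle of weight $\mu+2\rho$ gives an additive map
$$
\tau:H^0\big(p\mu+2(p-1)\rho\big)\longrightarrow H^0(\mu),\qquad \tau(a^pf)=a\,\tau(f)\quad(a\in K);
$$
see \cite[Section 1.3]{BrK}. The Cartier operator is canonical, so $\tau$ commutes with right translation by $G(K)^m$.

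Restrict functions to a big cell $(Uv)^m$, where $v\in G(K)$, and choose any polynomial coordinates $y$ on this affine space. Up to an overall nonzero constant,
\begin{align}\label{trace}
\tau(a\,y^{e})=\begin{cases}a^{1/p}\,y^{(e+\one)/p-\one}&\text{if $p$ divides every entry of $e+\one$,}\\0&\text{otherwise.}\end{cases}
\end{align}

\begin{lemma}\label{degree}
If $\deg_if\le pd+2(p-1)$ for an integer $d\ge0$, then $\deg_i\tau(f)\le d$.
\end{lemma}

\begin{proof}
Choose $v$ normalizing $H$ with $vx_i(t)v^{-1}\in U$. Write $U$ as the product of its root subgroups, with this one last. On $(Uv)^m$, the substitution in (V3) adds a nonzero constant multiple of $t$ to the last coordinate of each factor, and fixes the other coordinates. After a linear change of coordinates it adds $t$ to a single coordinate. Thus $\deg_i$ is the degree in that coordinate. By (\ref{trace}),
$$
\deg_i\tau(f)\le\frac{pd+2(p-1)+1}{p}-1=d+1-\frac1p ,
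$$
and the degree is an integer.
\end{proof}

\subsection{The reduction}

\begin{theorem}\label{two}
Suppose that for some $N\ge1$ there are nonzero $f_1,f_2\in\mathcal A$, of types $N(\vec\lambda,\ell)$ and $(N+1)(\vec\lambda,\ell)$, with
$$
(N+1)\lead f_1=N\lead f_2 .
$$
Then $\V(\vec\lambda,\ell)\ne0$.
\end{theorem}

\begin{proof}
Put $e=\lead_yf_2-\lead_yf_1$. This is an integer vector with $\lead_yf_1=Ne$ and $\lead_yf_2=(N+1)e$. Let $p>N^2$ be a prime that does not divide the leading coefficient of $\sigma$, $f_1$ or $f_2$. Write $p=aN+b(N+1)$ with $a,b\ge0$, and set
$$
f=\sigma^{p-1}f_1^af_2^b .
$$
Regard $f$ as a function over $K=\overline{\mathbb F_p(\zeta_1,\dots,\zeta_m)}$. It lies in the domain of $\tau$ for $\mu=(\lambda_1,\dots,\lambda_m)$.

We have $\lead_yf=(p-1)\one+pe$, and the leading coefficient of $f$ is prime to $p$. So the coefficient of $y^{(p-1)\one+pe}$ in $f$ is a nonzero element of $\mathbb F_p[\zeta^{\pm1}]$. By (\ref{trace}), the coefficient of $y^e$ in $\tau(f)$ is nonzero. Hence $\tau(f)\ne0$.

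The function $\tau(f)$ satisfies (V1) by construction. Since $f$ has weight $p(\lambda_\infty-\lambda_0)$ under $H$, equivariance gives (V2). Since $\deg_if\le 2(p-1)+pd_i$, Lemma \ref{degree} gives (V3). Thus $\tau(f)$ has type $(\vec\lambda,\ell)$ over $K$.

It remains to return to characteristic $0$. The functions satisfying (V1) over $\Z$ form a free module of finite rank, whose formation commutes with base change by Kempf's vanishing theorem. In a basis of this module, (V2) and (V3) form a finite system of linear equations with coefficients in $\Z[\zeta^{\pm1}]$, independent of $p$. Every minor of the system whose size is the number of unknowns vanishes modulo all large primes, and is therefore zero. So the system has a nonzero solution at every $\zeta\in(\C^\times)^m$, and Proposition \ref{model} applies.
\end{proof}

\section{Determinantal methods}\label{dets}

\subsection{Block determinants}

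For $1\le j\le m$, let $\gamma^j$ be the matrix with $2n$ rows, and columns indexed by $\Z$, whose column $k$ is $\zeta_j^k$ times column $k\bmod 2n$ of $g_j$. Let $\gamma^j[c]$ consist of its first $c$ rows, and let $\gamma^j[c;a,b]$ consist of the columns $a+1,\dots,b$ of $\gamma^j[c]$.

A \emph{pattern} of level $L$ consists of integers $a_\kappa\le b_\kappa$ for $1\le\kappa\le L$, and integers $0\le c_{j\nu}\le2n$ for $1\le j\le m$ and $1\le\nu\le L$, such that $\sum_\kappa(b_\kappa-a_\kappa)=\sum_{j,\nu}c_{j\nu}$. Given integers $X_{j\nu\kappa}$, form the determinant
$$
\Theta=\det\big(X_{j\nu\kappa}\,\gamma^j[c_{j\nu};a_\kappa,b_\kappa]\big)\in\mathcal A ,
$$
with block rows indexed by $(j,\nu)$ and block columns by $\kappa$.

\begin{lemma}\label{type}
The determinant $\Theta$ has type $(\vec\mu,L)$, where
$$
\mu_0=\sum_\kappa\omega_{\bar a_\kappa},\qquad \mu_j=\sum_\nu\omega_{\bar c_{j\nu}}\quad(1\le j\le m),\qquad \mu_\infty=\sum_\kappa\omega_{\bar b_\kappa}.
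$$
\end{lemma}

\begin{proof}
Multiplying $g_j$ on the left by an element of $B^-$ multiplies the block row $(j,\nu)$ on the left by the top left $c_{j\nu}\times c_{j\nu}$ block of that element. This gives (V1). Right multiplication by $h\in H$ scales column $k$ of every $\gamma^j$ by $(\omega_{\bar k}-\omega_{\overline{k-1}})(h)$. These factors telescope, which gives (V2).

The substitution in (V3) adds $\pm t$ times column $k$ of $\gamma^j$ to column $k+1$ whenever $\bar k=i$, with a sign independent of $j$. The operations internal to a block column do not change $\Theta$, and we undo them. The only columns that still involve $t$ are the first columns of the blocks with $\bar a_\kappa=i$, and each of these has degree at most $1$ in $t$.
\end{proof}

\subsection{The splitting}\label{splitting}

\begin{proof}[Proof of Proposition \ref{sigma}]
Let $\Pi$ be the set of the $2n$ ordered pairs $(a,b)$ such that $a$ and $b$ are adjacent, in either order, in the list (\ref{zigzag}). For $(a,b)\in\Pi$, define integers $k_0=a,k_1,\dots,k_m$ by requiring that $0<k_j-k_{j-1}<2n$, and that $k_j$ be congruent modulo $2n$ to $a$ for even $j$ and to $b$ for odd $j$. Let $\Theta_{ab}$ be the determinant for the level $1$ pattern
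$$
a_1=k_0,\qquad b_1=k_m,\qquad c_{j1}=k_j-k_{j-1},
$$
with all coefficients $X$ equal to $1$. Put
$$
\sigma=\prod_{(a,b)\in\Pi}\Theta_{ab}.
$$

By Lemma \ref{type}, $\Theta_{ab}$ has level $1$, with $\mu_0=\mu_\infty=\omega_a$ (as $m$ is even) and $\mu_j=\omega_{|b-a|}$. Each of $1,\dots,n$ occurs exactly twice as $|b-a|$, and each of $0,\dots,n$ occurs at most twice as $a$. This gives the assertions about (V1), (V2) and $\deg_i$.

Take the Laplace expansion of $\Theta_{ab}$ along its block rows. Its terms correspond to the distributions of the columns among the $m$ blocks, and giving column $k$ to block $j$ contributes $\zeta_j^k$. Since $\zeta_m>\dots>\zeta_1$, the largest monomial in $\zeta$ arises only when block $j$ receives the columns $k_{j-1}+1,\dots,k_j$ for every $j$. Up to sign, its coefficient is
\begin{align}\label{coeff}
\phi_{ab}(g_1)\,\phi_{ba}(g_2)\,\phi_{ab}(g_3)\cdots\phi_{ba}(g_m).
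\end{align}
Here, for $a<b$ and $c=b-a$, the function $\phi_{ab}(g)$ is the minor on the first $c$ rows and the columns in $J_c$, and $\phi_{ba}(g)$ is the minor on the first $2n-c$ rows and the columns not in $J_c$.

The first of these is $\pm\Delta_c(gw)$. By Jacobi's identity, the second is, up to sign, the minor of $g^{-1}$ on the rows in $J_c$ and the last $c$ columns. Since $g$ is symplectic, this is, up to sign, the minor of $g$ on the first $c$ rows and the columns $2n+1-k$ with $k\in J_c$. So $\phi_{ba}(g)=\pm\Delta_c(gww_0)$.

In particular (\ref{coeff}) is nonzero. As $\Pi$ is stable under reversal of pairs, the coefficient in $\sigma$ of the largest monomial in $\zeta$ is
$$
\pm\prod_{j=1}^m\prod_{c=1}^n\Delta_c(g_jw)\,\Delta_c(g_jww_0).
$$
At $g_j=u(y^j)w^{-1}$ the factors $\Delta_c(g_jw)$ equal $1$. Lemma \ref{knutson} now gives $\lead_y\sigma=\one$.
\end{proof}

Every weight in the type of $\Theta_{ab}$ is a vertex of the level one alcove. These types therefore span extremal rays of the cone generated by $\mathcal R_{m+2}(G)$. They are the $2n$ rays mentioned in the introduction.

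\subsection{A pattern for twice a given type}

Given $(\vec\lambda,\ell)$, define a pattern of level $2\ell$ as follows:
\begin{enumerate}[label=$\bullet$]
\item $a_1\le\dots\le a_{2\ell}$ are the numbers $\pm c$, for $c$ a height of $\lambda_0$;
\item $b_1\le\dots\le b_{2\ell}$ are the numbers $mn\pm c$, for $c$ a height of $\lambda_\infty$;
\item $c_{j1},\dots,c_{j,2\ell}$ are the numbers $c$ and $2n-c$, for $c$ a height of $\lambda_j$.
\end{enumerate}
Both sums in the definition of a pattern equal $R=2\ell mn$. Let $P_{j\nu\kappa}$ be the $R\times R$ matrix which has $\gamma^j[c_{j\nu};a_\kappa,b_\kappa]$ in block row $(j,\nu)$ and block column $\kappa$, and is zero elsewhere. For $N\times N$ integer matrices $X_{j\nu\kappa}$, the element
\begin{align}\label{blowup}
\det\Big(\sum_{j,\nu,\kappa}X_{j\nu\kappa}\otimes P_{j\nu\kappa}\Big)\in\mathcal A
\end{align}
is, up to sign, a determinant for this pattern repeated $N$ times. By Lemma \ref{type} it has type $N(2\vec\lambda,2\ell)$.

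\begin{proposition}\label{notnull}
If condition (b) of Theorem \ref{main} holds, then for some complex values of $\zeta$ and $g_1,\dots,g_m$ the tuple $(P_{j\nu\kappa})$ is not in the null cone.
\end{proposition}

\begin{proof}
Fix $\zeta$ with the $z_j=\zeta_j^{2n}$ distinct. Let $\Lambda=\C^{2n}\otimes\C[z^{\pm1}]$, with basis $e_k$, $k\in\Z$, where $e_{k+2n}=ze_k$. Then $\gamma^j$ is the matrix of the map
$$
\Lambda\to\C^{2n},\qquad v\mapsto g_jD_j\,v(z_j),\qquad D_j=\op{diag}(\zeta_j,\zeta_j^2,\dots,\zeta_j^{2n}).
$$
Define flags by
$$
F^0_c=\langle e_{2n-c+1},\dots,e_{2n}\rangle,\qquad F^\infty_c=\langle e_1,\dots,e_c\rangle,\qquad F^j_c=(g_jD_j)^{-1}F^0_c\quad(1\le j\le m).
$$
They are isotropic, because $D_j$ preserves the form up to a scalar. Every tuple of isotropic flags in which $F^0$ and $F^\infty$ are opposite is $G$-conjugate to one of this shape. By Corollary \ref{ss}, we can therefore choose the $g_j$ so that $\pdeg\cS\le0$ for all subbundles $\cS$. We verify condition (ii) of Theorem \ref{null}.

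For a $\C[z^{\pm1}]$-submodule $M\subseteq\Lambda$, let $M_{>a}$ and $M_{\le b}$ be its intersections with the spans of the $e_k$ with $k>a$ and with $k\le b$. Let $\chi_M(a,b)$ be the dimension of the kernel, minus that of the cokernel, of the difference map
\begin{align}\label{cech}
M_{>a}\oplus M_{\le b}\to M .
\end{align}
The matrices $P_{j\nu\kappa}$ act on $\bigoplus_\kappa(\Lambda_{>a_\kappa}\cap\Lambda_{\le b_\kappa})$. Let $Y$ be a subspace of this sum, let $Y_\kappa\subset\Lambda$ be its projections, and let $M$ be the submodule generated by all the $Y_\kappa$. The saturation $\overline M$ of $M$ in $\Lambda$ is the module of sections over $\C^\times$ of a subbundle $\cS\subseteq\mathcal O^{2n}$. Let $r$ be the rank of $\cS$, and let $\delta=\dim\overline M/M<\infty$.

\emph{Step 1: an upper bound for $\dim Y$.}
Fix $\kappa$. As a vector space, $M$ is spanned by the subspaces $z^qY_{\kappa'}$. The sequences $(a_\kappa)$ and $(b_\kappa)$ are weakly increasing, and each lies in an interval of length $2n$. Hence $z^qY_{\kappa'}\subseteq M_{>a_\kappa}$ if $q>0$, or if $q=0$ and $\kappa'\ge\kappa$. In all other cases $z^qY_{\kappa'}\subseteq M_{\le b_\kappa}$. So (\ref{cech}) is surjective for $(a_\kappa,b_\kappa)$. Its kernel contains a copy of $Y_\kappa$, whence $\dim Y_\kappa\le\chi_M(a_\kappa,b_\kappa)$.

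Since $z$ acts invertibly on the finite-dimensional space $\overline M/M$, both $\overline M_{>a}$ and $\overline M_{\le b}$ map onto it. The quotient of the complex (\ref{cech}) for $\overline M$ by the one for $M$ is thus $(\overline M/M)^2\to\overline M/M$. Hence $\chi_M=\chi_{\overline M}-\delta$.

For $\overline M$, the map (\ref{cech}) is the \v Cech complex of a modification of $\cS$ at $0$ and $\infty$. For $(a,b)=(0,mn)$ this modification is $\cS(m/2-1)$, so $\chi_{\overline M}(0,mn)=\deg\cS+rm/2$. Let $0\le c\le n$. Changing $a$ from $0$ to $-c$ adds $s^0_c$ to this number, and changing it to $c$ adds $s^0_{2n-c}-r$. Likewise, changing $b$ from $mn$ to $mn+c$ adds $s^\infty_c$, and changing it to $mn-c$ adds $s^\infty_{2n-c}-r$. Summing over $\kappa$ gives
\begin{align}\label{upper}
\dim Y\le 2\ell\deg\cS+\ell rm+\wt_0\cS+\wt_\infty\cS-2\ell\delta .
\end{align}

\emph{Step 2: a lower bound for the image.}
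Since $\gamma^j(zv)=z_j\gamma^j(v)$, we have
$$
\sum_{j,\nu,\kappa}P_{j\nu\kappa}Y=\bigoplus_{j,\nu}\gamma^j[c_{j\nu}](M).
$$
The space $\gamma^j[c](\overline M)$ has dimension $r-s^j_{2n-c}$. Its subspace $\gamma^j[c](M)$ has codimension at most $\delta_j=\dim\overline M/(M+(z-z_j)\overline M)$. The $z_j$ are distinct, so $\sum_j\delta_j\le\delta$. Therefore
\begin{align}\label{lower}
\dim\sum_{j,\nu,\kappa}P_{j\nu\kappa}Y\ge\sum_{j=1}^m(\ell r-\wt_j\cS)-2\ell\delta .
\end{align}

Together, (\ref{upper}) and (\ref{lower}) give $\dim Y-\dim\sum P_{j\nu\kappa}Y\le\pdeg\cS\le0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The equivalences}

Condition (c) trivially implies (a), and (a) implies (b) by Corollary \ref{ss}. Assume (b).

For $N\ge R$, let $\mathcal D_N$ be the set of invariants $\det(\sum_\iota X_\iota\otimes P_\iota)$ of a tuple of $R\times R$ matrices, where the $X_\iota$ are $N\times N$ integer matrices and $\iota$ runs over the triples $(j,\nu,\kappa)$. These invariants are homogeneous of degree $NR$. Evaluating them at our tuple $P=(P_{j\nu\kappa})$ gives the elements (\ref{blowup}). By Proposition \ref{notnull} and Theorem \ref{null}, these elements are not all zero. They involve only finitely many monomials in all, so there is a largest leading exponent $\eta_N$ among the nonzero ones. We claim that
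\begin{align}\label{slopes}
\eta_N/N=\eta_{N'}/N'\qquad\text{for all }N,N'\ge R .
\end{align}

By Theorem \ref{null}, the common zero set of $\mathcal D_N$ is the null cone. By Hilbert's theorem, the ring of invariants is then integral over the subalgebra generated by $\mathcal D_N$. Choose $\Phi\in\mathcal D_{N'}$ with $\lead\Phi(P)=\eta_{N'}$. It satisfies a homogeneous equation
$$
\Phi^q+\Psi_1\Phi^{q-1}+\dots+\Psi_q=0 ,
$$
in which $\Psi_i$ is either zero or a form of degree $iN'/N$ in elements of $\mathcal D_N$. Evaluate this equation at $P$, in the ring $\C[\zeta^{\pm1},y]$. The leading monomial of $\Phi(P)^q$ must occur in another summand. So for some $i\ge1$ we have, in the lexicographic order,
$$
q\,\eta_{N'}\le\frac{iN'}{N}\,\eta_N+(q-i)\,\eta_{N'} .
$$
That is, $\eta_{N'}/N'\le\eta_N/N$. Exchanging $N$ and $N'$ proves (\ref{slopes}).

Let $f_1$ and $f_2$ be elements (\ref{blowup}) for $N=R$ and $N=R+1$, with leading exponents $\eta_R$ and $\eta_{R+1}$. Their types are $R(2\vec\lambda,2\ell)$ and $(R+1)(2\vec\lambda,2\ell)$. By (\ref{slopes}), Theorem \ref{two} applies to $(2\vec\lambda,2\ell)$, and gives (c).

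\subsection{Optimality}

We have shown that $2$ is a quantum saturation factor. For $n\ge2$, saturation fails for tensor products of $\Sp(2n)$ \cite{KM}: there are three dominant weights, with sum in the root lattice, which have no tensor invariant although a multiple of them has one. For large $\ell$ they give an element of $\mathcal C_3(G)$ outside $\mathcal R_3(G)$. So $1$ is not a quantum saturation factor. \qed

\section{Related Results}\label{related}

\subsection{Curves of positive genus}

The factor $2$ is valid in every genus. In positive genus the reason is elementary.

\begin{proposition}
Let $\lambda_1,\dots,\lambda_s$ be weights of $\Sp(2n)$ of level at most $\ell$. On a smooth projective curve of positive genus, the space of conformal blocks with weights $2\vec\lambda$ and level $2\ell$ is nonzero.
\end{proposition}

\begin{proof}
The fusion product of the $\lambda_j$ is nonzero, so $((0,\vec\lambda,\mu),\ell)\in\mathcal R_{s+2}(G)$ for some $\mu$. By symmetry $((\mu,\vec\lambda,0),\ell)$ lies there too, and hence so does the sum $((\mu,2\vec\lambda,\mu),2\ell)$. All representations of $\Sp(2n)$ are self-dual. The factorization rule therefore gives the result, with weight $\mu$ on one handle and weight $0$ on the others.
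\end{proof}

\subsection{Comparison with type $A$}\label{typeA}

The additive eigencone of $\Sp(2n)$ is a linear section of that of $\SL(2n)$, and the saturation theorem of \cite{BK10} is deduced from the Knutson--Tao theorem through this comparison. The multiplicative analogue is false, so Theorem \ref{main} does not follow from \cite{Bel} in the same way.

Take $n=2$, $\ell=1$ and $\lambda_1=\lambda_2=\lambda_3=\omega_1$. Each conjugacy class in (b) has eigenvalues $-1,-1,1,1$. In $\op{SU}(4)$ there is a solution:
$$
\op{diag}(-1,-1,1,1)\cdot\op{diag}(-1,1,-1,1)\cdot\op{diag}(1,-1,-1,1)=1 .
$$
Three involutions with product $1$ commute, and a dimension count shows that in any solution the four joint eigenspaces are lines. The joint eigenspaces of commuting symplectic involutions have even dimension. So there is no solution in $\Sp(4)$.

\subsection{Other types}

Apart from notation, the proof of Theorem \ref{two} uses the symplectic group only through Proposition \ref{sigma}. Our construction of $\sigma$ depends on the zigzag order (\ref{zigzag}) on the affine Dynkin diagram of type $C$, which is a path. We do not know a substitute for diagrams with a branch node.

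\begin{question}
Does an element with the properties in Proposition \ref{sigma} exist for $\op{Spin}(n)$, in suitable coordinates on a big cell? Is $2$ a quantum saturation factor for these groups?
\end{question}

\begin{thebibliography}{KKM09}

\bibitem[Bel08]{Bel} P. Belkale, \emph{Quantum generalization of the Horn conjecture}, J. Amer. Math. Soc. \textbf{21} (2008), 365--408.

\bibitem[BK10]{BK10} P. Belkale and S. Kumar, \emph{Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups}, J. Algebraic Geom. \textbf{19} (2010), 199--242.

\bibitem[BK16]{BK16} P. Belkale and S. Kumar, \emph{The multiplicative eigenvalue problem and deformed quantum cohomology}, Adv. Math. \textbf{288} (2016), 1309--1359.

\bibitem[BrK05]{BrK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[DM17]{DM} H. Derksen and V. Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. \textbf{310} (2017), 44--63.

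\bibitem[DW00]{DW} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13} (2000), 467--479.

\bibitem[Fal93]{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem[Fei26]{Fei} J. Fei, \emph{Three-point conformal blocks in type $A$ via theta bases and Laurent phenomenon algebras}, arXiv:2612.05264.

\bibitem[FSV95]{FSV} B. Feigin, V. Schechtman and A. Varchenko, \emph{On algebraic equations satisfied by hypergeometric correlators in WZW models. II}, Comm. Math. Phys. \textbf{170} (1995), 219--247.

\bibitem[HS15]{HS} J. Hong and L. Shen, \emph{Tensor invariants, saturation problems, and Dynkin automorphisms}, Adv. Math. \textbf{285} (2015), 629--657.

\bibitem[KKM09]{KKM} M. Kapovich, S. Kumar and J. Millson, \emph{The eigencone and saturation for $\op{Spin}(8)$}, Pure Appl. Math. Q. \textbf{5} (2009), 755--780.

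\bibitem[KM06]{KM} M. Kapovich and J. Millson, \emph{Structure of the tensor product semigroup}, Asian J. Math. \textbf{10} (2006), 493--540.

\bibitem[Kie18]{Kiers} J. Kiers, \emph{On the saturation conjecture for $\op{Spin}(2n)$}, arXiv preprint, April 2018.

\bibitem[Kin94]{King} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem[Knu09]{Knu} A. Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

\bibitem[KLS13]{KLS} A. Knutson, T. Lam and D. Speyer, \emph{Positroid varieties: juggling and geometry}, Compos. Math. \textbf{149} (2013), 1710--1752.

\bibitem[KT99]{KT} A. Knutson and T. Tao, \emph{The honeycomb model of $GL_n(\C)$ tensor products I: proof of the saturation conjecture}, J. Amer. Math. Soc. \textbf{12} (1999), 1055--1090.

\bibitem[Mat90]{Mat} O. Mathieu, \emph{Filtrations of $G$-modules}, Ann. Sci. \'Ecole Norm. Sup. \textbf{23} (1990), 625--644.

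\bibitem[MR96]{MR96} V. Mehta and T. Ramadas, \emph{Moduli of vector bundles, Frobenius splitting, and invariant theory}, Ann. of Math. \textbf{144} (1996), 269--313.

\bibitem[MR85]{MR85} V. Mehta and A. Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. \textbf{122} (1985), 27--40.

\bibitem[MW98]{MW} E. Meinrenken and C. Woodward, \emph{Hamiltonian loop group actions and Verlinde factorization}, J. Differential Geom. \textbf{50} (1998), 417--469.

\bibitem[OAI26]{OAI} OpenAI, \emph{Tensor saturation for even spin groups}, preprint, September 2026, github.com/openai/math.

\bibitem[PRV67]{PRV} K. Parthasarathy, R. Ranga Rao and V. Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. \textbf{85} (1967), 383--429.

\bibitem[Sam12]{Sam} S. Sam, \emph{Symmetric quivers, invariant theory, and saturation theorems for the classical groups}, Adv. Math. \textbf{229} (2012), 1104--1135.

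\bibitem[TW03]{TW} C. Teleman and C. Woodward, \emph{Parabolic bundles, products of conjugacy classes and Gromov--Witten invariants}, Ann. Inst. Fourier \textbf{53} (2003), 713--748.

\end{thebibliography}

\end{document}
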